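\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\q}{\mathfrak q}
\newcommand{\n}{\mathfrak n}
\newcommand{\w}{\mathbf w}
\newcommand{\W}{\mathbf W}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\title[Finite energy solutions for the Ginzburg-Landau equations]{Finite energy solutions for the\\ Ginzburg-Landau equations in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Ginzburg-Landau, or Abelian Higgs, equations
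$$-\Delta_A\phi=\tfrac\lambda2(1-|\phi|^2)\phi,\qquad \curl\curl A=\Im(\bar\phi\nabla_A\phi)$$
in the whole space, with no applied field. In dimension two they have vortex solutions. In dimension four or more a scaling argument excludes nontrivial solutions of finite energy. We treat the remaining dimension, and prove that in $\R^3$ there are infinitely many finite energy solutions for every $\lambda>e^2$. They are closed twisted tubes of magnetic flux, containing a cluster of nested superconducting shells.
\end{abstract}

\maketitle

\section{Introduction}

We study the Ginzburg-Landau equations
\begin{equation}\label{GL}
-\Delta_A\phi=\frac\lambda2(1-|\phi|^2)\phi,\qquad \curl\curl A=\langle i\phi,\nabla_A\phi\rangle\qquad\hbox{in }\R^3,
\end{equation}
where $\phi$ is a complex function, $A$ is a vector field, $\nabla_A=\nabla-iA$, $\langle z,z'\rangle=\Re(\bar zz')$ and $\lambda>0$. They describe a superconductor which fills the space, and their solutions are the critical points of
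$$\E(\phi,A)=\frac12\int|\nabla_A\phi|^2+|\curl A|^2+H^2(1-|\phi|^2)^2,\qquad H:=\frac{\sqrt\lambda}2 .$$
A solution is \emph{trivial} if its energy is zero, that is, if it is gauge equivalent to $(1,0)$.

In the plane there are many solutions of finite energy. Radial vortices exist for every degree and every $\lambda$ \cite{BC}, all finite energy solutions are classified for $\lambda=1$ \cite{JT}, and Ting and Wei \cite{TW} found non-radial ones for $\lambda>1$. For non-radial vortices without magnetic field, see the recent paper \cite{CLWY}. In dimension four or more, on the contrary, scaling shows that finite energy solutions are trivial \cite[Chapter II]{JT}.

In dimension three scaling only gives the virial identity
\begin{equation}\label{virial}
\mathcal V(\phi,A):=\int|\nabla_A\phi|^2+3H^2(1-|\phi|^2)^2-|\curl A|^2=0,
\end{equation}
which does not decide the matter. There is no topological charge that would force a solution to exist, and a closed vortex line tends to shrink under its own tension. Closed vortices have been discussed in physics since the seventies \cite{dV}. However, the three-dimensional solutions that we know of have infinite energy, like straight vortices or the non-magnetic helices of \cite{DDMR}, or need an applied field \cite{Y}, or move \cite{BOS}, or belong to models with further fields or further terms in the energy \cite{FN,RV}. As far as we know, the following question has been open:
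\begin{center}
\emph{does \eqref{GL} have a nontrivial solution of finite energy?}
\end{center}

We show that it does. The scheme takes its $k$-fold symmetric rings from the bubble clusters built by Battaglia, Ianni and Pistoia \cite{BIP} for the planar Lane-Emden problem. There, different profiles are nested around one centre and hold each other in equilibrium. A $k$-fold symmetry allows a whole ring of $k$ peaks to be carried by a single profile, through the variable $x^k$, and leaves only one direction in the kernel. All the scales are expressed through the relative weight $\eta$ of the profiles, which is chosen last, so that the cluster neither shrinks nor expands.

Our profiles are thin superconducting shells, nested around a large circle and separated by normal material. The phases of two consecutive shells differ by $k$ turns along the circle. Thus the gap between them carries a ring of $k$ flux quanta, which we never need to resolve into single vortices. Each shell carries a current that turns the magnetic field slightly, so the field is parallel to the circle in the core and winds around it further out. The parallel component pulls the circle in and the winding component pushes it out. Their relative weight is our parameter $\eta$.

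\begin{theorem}\label{main}
Let $\lambda>e^2$. There exist $k_0$ and $C>0$ such that, for every integer $k\ge k_0$, problem \eqref{GL} has a smooth solution $(\phi_k,A_k)$ which is invariant under the rotation of angle $2\pi/k$ about the vertical axis and satisfies
$$k/C\le\E(\phi_k,A_k)\le Ck.$$
More than half of its energy lies within distance $C$ of a horizontal circle with radius in $[k/C,Ck]$. In particular, \eqref{GL} has infinitely many finite energy solutions which are distinct up to gauge transformations and rigid motions.
\end{theorem}

We first build a straight periodic tube of large width $R$, which solves \eqref{GL} up to an error $e^{-c\sqrt R}$, and then bend it. The hardest point is the linear theory, because eigenvalues of the linearized operator may cross zero as $R$ varies. We prove that suitable values of $R$ leave a spectral gap of polynomial size, which is enough.

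\begin{remark}
The number $e^2$ has a simple origin. Take a normal tube with an axial field $b$ in $r<1$ and an azimuthal field $b/r$ in $1<r<b/H$, so that the field equals the critical value $H$ on the boundary. Its virial is proportional to $1-\log(b/H)$ and vanishes for $b=eH$. The shells which turn the field are available below the upper critical field $2H^2$, and $eH<2H^2$ means $\lambda>e^2$. We do not claim that this threshold is optimal, and we make no claim about stability.
\end{remark}

\begin{remark}
Some further ideas are borrowed. Magnetic equilibria made of nested current sheets appear in plasma physics, see Bruno and Laurence \cite{BL}. The computations in Subsection \ref{s:low} are modelled on Newcomb's analysis of the screw pinch \cite{N}. Resonances of concentrating layers were avoided along sequences of parameters by Malchiodi and Montenegro \cite{MM}. The order of symmetry was used as the large parameter by Wei and Yan \cite{WY}.
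\end{remark}

Section \ref{s2} introduces the profiles and the ansatz. In Section \ref{s3} we choose the parameters and estimate the error. Section \ref{s4} contains the linear theory. In Section \ref{s5} we bend the tube, solve the nonlinear problem and fix $\eta$.

\medskip
\emph{Notations.} The letters $c,C$ denote positive constants which, until the last subsection, are independent of $R$ and $k$. A quantity is \emph{negligible} if it is $O(e^{-c\sqrt R})$. We write $(\cdot,\cdot)$ and $\|\cdot\|_2$ for the real scalar product and the norm of $L^2$, and we identify vector fields with $1$-forms.

\section{The ansatz}\label{s2}

\subsection{The building blocks: planar layers}
A \emph{layer} is a solution $(F,P):\R\to(0,\infty)\times\R^2$ of
\begin{equation}\label{layer}
F''=\big(|P|^2+2H^2(F^2-1)\big)F,\qquad P''=F^2P
\end{equation}
such that $F\to0$ and $P'\to b^-\ne0$ as $t\to-\infty$, and which is of one of two kinds. For a \emph{film}, $F\to0$ and $P'\to b^+\ne0$ as $t\to+\infty$. For a \emph{wall}, $(F,P)\to(1,0)$ as $t\to+\infty$. We call $b^\pm$ the \emph{data}, and a side where $F\to0$ a \emph{normal side}. By comparison, these limits are reached exponentially fast.

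Put $V=|P|^2+2H^2(3F^2-1)$ and, for $(u,v):\R\to\R\times\R^2$,
\begin{align*}
\n(u,v)&=\int u'^2+(1+|P|^2)u^2+|v'|^2+F^2|v|^2,\\
\q(u,v)&=\int u'^2+Vu^2+|v'|^2+F^2|v|^2+4Fu\,P\cdot v .
\end{align*}
Let $\mathcal H$ be the Hilbert space with squared norm $\n$. Compactly supported functions are dense in it, because $v=o(|t|^{1/2})$ at infinity. We have
\begin{equation}\label{qn}
\q=\n+\int(\lambda-1)F^2u^2-\Big(1+\frac\lambda2\Big)(1-F^2)u^2+4Fu\,P\cdot v,
\end{equation}
and the last two terms are compact on $\mathcal H$.

A layer is \emph{nondegenerate} if there is $Z\in C_c^\infty(\R)$ with $\int ZF'\ne0$ such that $\q\ge c\,\n$ whenever $\int Zu=0$. By \eqref{qn}, this holds if $\q\ge0$ and $\q$ vanishes only on the multiples of $(F',P')$.

\begin{lemma}\label{planar}
Let $\mathbf e\in\R^2$ be a unit vector. There is a nondegenerate wall with $b^-=H\mathbf e$. For almost every $b\in(H,2H^2)$ there is a nondegenerate film with $b^\pm=b\,\mathbf e$. In both cases $P=G\mathbf e$ for a scalar function $G$.
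\end{lemma}

\begin{proof}
If $P=G\mathbf e$, the component of $v$ orthogonal to $\mathbf e$ gives a separate positive term in $\q$. So we take $v$ scalar. On an interval where $F'G'\ne0$, write $u=F'\xi$ and $v=G'\zeta$. Differentiating \eqref{layer} and integrating by parts gives
\begin{equation}\label{ground}
\q(u,v)=\int F'^2\xi'^2+G'^2\zeta'^2-2FGF'G'(\xi-\zeta)^2
\end{equation}
for compactly supported functions. By density and Fatou's lemma, the inequality $\ge$ holds in general.

\emph{The wall.} By \cite{CHMO}, after scaling and reflection, the scalar system \eqref{layer} has a solution with $0<F<1$, $F'>0$, $G<0<G'$, $(F,G')(-\infty)=(0,H)$ and $(F,G)(+\infty)=(1,0)$. It is nondegenerate by \eqref{ground}.

\emph{Existence of films.} For $H<b<2H^2$ we minimize
$$I_b=\int_0^\infty F'^2+G^2F^2+(G'-b)^2+H^2(F^4-2F^2)$$
over $F\in H^1$ with $tF\in L^2$, and $G=bt+g$ with $g(0)=0$, $g'\in L^2$. Testing with $g=0$ and a small multiple of $e^{-bt^2/2}$ shows that the infimum is negative. We may assume $0\le F\le1$. If $T$ is the last point where $G=2H$, then $\|g'\|_2^2\ge(bT-2H)^2/T\ge b^2T-4bH$. Hence
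$$I_b\ge\Big(1-\frac{H^2}{b^2}\Big)\|g'\|_2^2+\int_0^\infty F'^2+\frac12\int_T^\infty G^2F^2-C .$$
Since $G\ge bt-\|g'\|_2\sqrt t$, minimizing sequences are bounded and a minimizer exists. It has $F>0$, and $G,G'>0$ on $(0,\infty)$. Extending $F$ evenly and $G$ oddly we get a film. The operator $-\partial_t^2+V$ has the positive strict supersolution $F$, and $(-\partial_t^2+V)F'=-2GG'F$. So $F'<0$ on $(0,\infty)$.

\emph{Nondegeneracy of films.} The form $\q$ splits according to parity. For $u$ odd and $v$ even we apply \eqref{ground} on $(0,\infty)$; there is no boundary term because $u(0)=G''(0)=0$. Thus in this class $\q\ge0$, with null space spanned by $(F',G')$.

For $u$ even and $v$ odd, $\q\ge0$ by minimality. An element of the null space satisfies $v''=F^2v+2FGu$ and $v'(\infty)=0$. We claim that it vanishes if $v(\infty)=0$. Indeed on $(0,\infty)$ the pair $(|u|,-|v|)$ is also in the null space, so we may assume $u\ge0\ge v$. Iterating
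$$v(t)=\int_t^\infty(s-t)(F^2v+2FGu)\,ds$$
gives $v\ge0$. Hence $v=0$, and then $u=0$.

So this null space has dimension at most one. If $(u,v)$ spans it, the derivative in $b$ at fixed $(F,g)$ satisfies
$$\partial_bI_b'[(u,v)]=2\int_0^\infty t(F^2v+2FGu)\,dt=-2v(\infty)\ne0.$$
As $I_b''$ is symmetric and Fredholm, the smooth map $(b,F,g)\mapsto I_b'$ is a submersion at every minimizer. The zeros at which it is a submersion form a separable one-dimensional manifold. By Sard's theorem, almost every $b$ is a regular value of the projection $(b,F,g)\mapsto b$ on this manifold. For such $b$ the null space is trivial.
\end{proof}

We call \emph{good} the values of $b$ given by Lemma \ref{planar}.

\subsection{A refinement: curved layers}
For $h\in L^\infty(\R)$ close to $1$, let $\Sigma=\mathrm{diag}(1/h,h)$. Given a nondegenerate layer $(F,P_*)$ with data $b_*^\pm$, consider
\begin{equation}\label{curved}
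\begin{gathered}
-(hf')'+\big(P\cdot\Sigma P+2H^2h(f^2-1)\big)f=\kappa Z,\qquad(\Sigma P')'=f^2\Sigma P,\\
\int Z(f-F)=0 .
\end{gathered}
\end{equation}
We require $f\to0$ and $\Sigma P'\to b^\pm$ on the normal sides, and $(f,P)\to(1,0)$ on the other side of a wall. Define $P^0$ by $\Sigma(P^0)'=P_*'+b^\pm-b_*^\pm$ for $\pm t>0$. For a film we set $P^0(0)=P_*(0)$. For a wall we set $b^+=b_*^+=0$ and $P^0(+\infty)=0$.

\begin{lemma}\label{curvedlemma}
For $(h,b^\pm)$ near $(1,b_*^\pm)$, problem \eqref{curved} has a solution such that $(f-F,P-P^0)\in\mathcal H$ and $\kappa\in\R$ depend smoothly on $(h,b^\pm)$ and vanish at $(1,b_*^\pm)$. Moreover:
\begin{enumerate}
\item[(i)] $f>0$. On the normal sides, for $\pm t\ge C$,
\begin{equation}\label{tail}
\mp f'\ge c|t|f,\qquad f+|f'|+\Big|P-d^\pm-\int_0^t\Sigma^{-1}b^\pm\Big|\le Ce^{-|t|},
\end{equation}
where $d^\pm\in\R^2$ depend smoothly on $(h,b^\pm)$. On the other side of a wall, $1-f$, $P$ and their derivatives are $O(e^{-t/2})$.
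\item[(ii)] If $h=1$, then $2\kappa\int Zf'$ equals $|b^-|^2-|b^+|^2$ for a film and $|b^-|^2-H^2$ for a wall. When this number is zero, $(f,P)$ is a nondegenerate layer.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $f=F+u$ and $P=P^0+v$. Since $|v|\le C(1+|P_*|)^{1/2}\n^{1/2}$, the weak form of \eqref{curved} is a sum of bounded multilinear expressions in $(u,v)\in\mathcal H$, $h$, $1/h$ and $b^\pm$. Its derivative in $(u,v,\kappa)$ at the base point is $\q$ bordered by $Z$, which is invertible by nondegeneracy. So the implicit function theorem applies.

On the normal sides $|P|\ge c|t|-C$. Since $f$ is uniformly close to $F$, the maximum principle gives $f>0$. On a right normal side, for large $t$,
$$-(hff')(t)\ge c\int_t^\infty\big(f'^2+s^2f^2\big)ds\ge ct f(t)^2,$$
and a left side is treated in the same way. Thus $f$ has Gaussian decay. Integrating the second equation twice gives \eqref{tail}, with
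$$d^\pm=P(0)-\int_0^{\pm\infty}\Big(\int_0^s\Sigma^{-1}\Big)f^2\Sigma P\,ds,$$
which is again a bounded multilinear expression. On the other side of a wall, $P$ and $1-f$ solve linear equations with potentials close to $1$ and $\lambda$, the second with a source $O(|P|^2)$. This gives their decay.

For (ii), multiply the equations by $f'$ and $P'$ and integrate. Nondegeneracy persists because $\q$, $\n$ and $\int Zf'$ vary continuously.
\end{proof}

\subsection{The final ansatz: gluing the layers}\label{s:glue}
We use coordinates $(x_1,x_2,z)$ with $x_1+ix_2=re^{i\theta}$. The pair
$$\phi=f(r)e^{i(\nu\theta+\gamma z)},\qquad A=A_\theta(r)e_\theta+A_z(r)e_z$$
solves \eqref{GL} if $f$ and $p=(p_1,p_2):=(A_\theta-\nu/r,\,A_z-\gamma)$ satisfy
\begin{equation}\label{radial}
f''+\frac{f'}r=\big(|p|^2+2H^2(f^2-1)\big)f,\quad\Big(p_1'+\frac{p_1}r\Big)'=f^2p_1,\quad p_2''+\frac{p_2'}r=f^2p_2 .
\end{equation}
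With $t=r-r_*$, $h=r/r_*$ and $P=(hp_1,p_2)$, these are the equations in \eqref{curved} with $\kappa=0$.

Take radii $0=\rho_0<\rho_1<\dots<\rho_n$ and numbers $\beta_j,\iota_j,\mu_j$ for $0\le j<n$, all positive except $\iota_0=0$. Set
$$\mathbf b(\rho)=(\beta_j,\iota_j/\rho)\qquad\hbox{for }\rho_j<\rho<\rho_{j+1}.$$
Up to a sign, these are the axial and azimuthal components of a current-free magnetic field. Let $\eta>0$, let $R_0$ be large and $R\in[R_0,2R_0]$. Put $L=\sqrt{R_0}$ and, for $1\le j\le n$,
$$r_j=R\rho_j,\qquad t_j=r-r_j,\qquad\nu_j=R^2(\mu_0+\dots+\mu_{j-1}),\qquad\gamma_j=(j-n)\eta R .$$

At $r_j$ we place a curved layer with data $\mathbf b(\rho_j\pm)$ and phase $\Theta_j=\nu_j\theta+\gamma_jz$. It is a film if $j<n$ and a wall if $j=n$. Its coefficient is $h_j(t)=1+t/r_j$ for $|t|\le3L$, extended continuously by constants. Let $\kappa_j$ and $d_j^\pm=(d_{j,1}^\pm,d_{j,2}^\pm)$ be as in Lemma \ref{curvedlemma}. We impose
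\begin{equation}\label{match}
\begin{cases}
\beta_j(\rho_{j+1}^2-\rho_j^2)/2=\mu_j+(\rho_{j+1}d^-_{j+1,1}-\rho_jd^+_{j,1})/R,&0\le j<n,\\
\iota_j\log(\rho_{j+1}/\rho_j)=\eta+(d^-_{j+1,2}-d^+_{j,2})/R,&1\le j<n,\\
\kappa_j=0,&1\le j\le n,
\end{cases}
\end{equation}
where $d_0^+=0$. By \eqref{tail}, the first two lines say that consecutive layers are asymptotic to the same current-free potential in the gap between them. In the core $r<r_1$ this potential is
\begin{equation}\label{core}
A^0=\tfrac12\beta_0r\,e_\theta+(\gamma_1+d^-_{1,2})e_z .
\end{equation}

We define $U=(\phi,A)$ as follows. For $|t_j|\le2L$ it is the $j$-th layer. Where all $|t_j|\ge3L$ and $r<r_n$, we take $\phi=0$ and the current-free potential. For $t_n\ge3L$ we take $f=1$ and $p=0$. For $2L\le|t_j|\le3L$ we interpolate $f$ and $A$ with a smooth monotone cut-off in $|t_j|/L$.

We call $R$ \emph{admissible} if all $\nu_j$ are integers. Then $U$ is smooth on
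$$\mathbb T=\R^2\times\big(\R/\tfrac{2\pi}{\eta R}\mathbb Z\big).$$
Let $S=\mathrm{diag}(1,-1,-1)$. A pair $(\psi,a)$ is \emph{symmetric} if $\psi\circ S=\bar\psi$ and $a\circ S=-Sa$. This is a symmetry of $\E$, and $U$ is symmetric.

\subsection{The reduction process}
For a smooth pair $U=(\phi,A)$ on $\mathbb T$ or $\R^3$, with $f=|\phi|$, and for $w=(\psi,a)\in H^1$, we set
$$\|w\|^2=\int|\nabla_A\psi|^2+|\psi|^2+|\nabla a|^2+|a|^2,\qquad\Gamma(w)=\operatorname{div}a-\langle i\phi,\psi\rangle .$$
We denote the dual norm by $\|\cdot\|_*$. To fix the gauge we use the functional
$$J(w)=\E(U+w)+\frac12\int\Gamma(w)^2=\E(U)+\E'(U)w+\frac12Q(w)+\mathscr N(w).$$
Here $Q(w)=\E''(U)[w,w]+\int\Gamma(w)^2$. An integration by parts gives
\begin{equation}\label{Q}
\begin{split}
Q(w)=\int&|\nabla_A\psi|^2+|\nabla a|^2+f^2(|\psi|^2+|a|^2)+(\lambda-1)\langle\phi,\psi\rangle^2\\
&-\frac\lambda2(1-f^2)|\psi|^2-4a\cdot\langle\nabla_A\phi,i\psi\rangle,
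\end{split}
\end{equation}
and the nonlinear term is
\begin{equation}\label{NL}
\mathscr N(w)=\int\langle\nabla_A\psi-ia\phi,-ia\psi\rangle+2H^2\langle\phi,\psi\rangle|\psi|^2+\frac12|a|^2|\psi|^2+\frac{H^2}2|\psi|^4 .
\end{equation}

\section{The choice of the parameters and the size of the error}\label{s3}

\subsection{The limit configuration}
By Lemma \ref{curvedlemma}(ii), the limit of \eqref{match} as $R\to\infty$ is
\begin{gather}
\beta_j(\rho_{j+1}^2-\rho_j^2)=2\mu_j\quad(j\ge0),\qquad\iota_j\log(\rho_{j+1}/\rho_j)=\eta\quad(j\ge1),\label{flux}\\
|\mathbf b|\hbox{ is continuous on }(0,\rho_n),\qquad|\mathbf b(\rho_n-)|=H.\label{pressure}
\end{gather}
The limit of \eqref{virial} is the vanishing of $\mathcal V_0:=\int_0^{\rho_n}(3H^2-|\mathbf b|^2)\rho\,d\rho$. Under \eqref{flux} and \eqref{pressure}, an integration by parts gives
\begin{equation}\label{V0}
\mathcal V_0=H^2\rho_n^2-\eta\sum_{j<n}\iota_j .
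\end{equation}

\begin{lemma}\label{limit}
There is a solution of \eqref{flux}, \eqref{pressure} and $\mathcal V_0=0$, with $\eta=\eta_*$, such that:
\begin{enumerate}
\item[(i)] the $\mu_j$ are rational;
\item[(ii)] $\mathbf b(\rho_j\pm)$ are the data of nondegenerate layers $(F_j,P_j)$;
\item[(iii)] $(2l+1)\beta_0+(d^-_{1,2})^2\ne2H^2$ for all integers $l\ge0$;
\item[(iv)] for fixed $\mu_j$ and $\eta$, the Jacobian of \eqref{flux}, \eqref{pressure} in $(\rho_j,\beta_j,\iota_j)$ is invertible, and along the resulting branch $\frac d{d\eta}\mathcal V_0(\eta_*)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that (iv) is automatic. Eliminate $\beta_j,\iota_j$ by \eqref{flux} and consider the energy per period
$$\mathcal W=\frac1\eta\Big(\sum_{j=0}^{n-1}\frac{2\mu_j^2}{\rho_{j+1}^2-\rho_j^2}+\frac{H^2\rho_n^2}2\Big)+\sum_{j=1}^{n-1}\frac\eta{\log(\rho_{j+1}/\rho_j)} .$$
The equations $\partial_{\rho_j}\mathcal W=0$ are \eqref{pressure}. When they hold, $\mathcal V_0=-\eta^2\partial_\eta\mathcal W$, as the scaling $(\rho,\eta)\mapsto(s\rho,\eta/s)$ shows. In the variables $\log\rho_j$ and $\log\eta$ every term of $\mathcal W$ is log-convex, because $\rho_{j+1}^2-\rho_j^2=2\rho_j\rho_{j+1}\sinh\log(\rho_{j+1}/\rho_j)$. A null vector of the Hessian must fix $\eta$ and all the ratios $\rho_{j+1}/\rho_j$, by the last sum, and must fix $\rho_n^2/\eta$. So the Hessian is positive definite, which gives (iv).

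The critical point therefore depends continuously on the $\mu_j$. Conditions (ii) and (iii) are open by Lemma \ref{curvedlemma}. So it is enough to find a solution satisfying (ii) and (iii), and then to perturb the $\mu_j$.

Since $\lambda>e^2$, there is a good $b_0\in(eH,2H^2)$ such that $2H^2/b_0$ is not an odd integer. By continuity there is $\iota\in(0,H)$ with
$$b_0^2=H^2-\iota^2+\iota^2e^{2H^2/\iota^2}.$$
Fix a large integer $n_1$. For small $\eta$, choose an integer $n>n_1$ and $\vartheta\in[1,2]$ such that
$$\iota_j:=\iota\min\{1,j/n_1\}^\vartheta\qquad\hbox{satisfy}\qquad\eta\sum_{j<n}\iota_j=H^2 .$$
This is possible because $\sum_{j<n_1}(j/n_1)^\vartheta$ varies by more than $1$ with $\vartheta$. Put $\rho_n=1$ and $\beta_{n-1}=\sqrt{H^2-\iota^2}$. Define the other $\rho_j$ by the second equation in \eqref{flux}, the other $\beta_j$ by
$$\beta_{j-1}^2=\beta_j^2+(\iota_j^2-\iota_{j-1}^2)/\rho_j^2,$$
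and the $\mu_j$ by the first equation in \eqref{flux}. Then \eqref{pressure} holds, and $\mathcal V_0=0$ by \eqref{V0}.

As $\eta\to0$, the radii $\rho_1,\dots,\rho_{n_1}$ tend to $e^{-H^2/\iota^2}$. At these radii $|\mathbf b|\to b_0$, and the jumps of $\mathbf b$ are at most $C/n_1$, with $C$ independent of $n_1$. System \eqref{layer} is invariant under rotations of $P$. So Lemma \ref{curvedlemma}(ii), applied to the film with field $b_0$, gives (ii) for $j\le n_1$ if $n_1$ is large and then $\eta$ is small. The first film is close to one with $\mathbf e=(1,0)$. Hence $d^-_{1,2}$ is as small as we wish, and (iii) follows.

For $n_1<j<n$ there is no jump, and
$$|\mathbf b(\rho_j)|^2=H^2-\iota^2+\iota^2e^{2(n-j)\eta/\iota}\in(H^2,4H^4).$$
For almost every $\eta$ all these values of $|\mathbf b|$ are good. The wall is given by Lemma \ref{planar}.
\end{proof}

From now on $n$, the $\mu_j$, the layers $(F_j,P_j)$ and their functions $Z_j$ are fixed. By (i), $R$ is admissible whenever $R^2$ is a multiple of a certain fixed integer.

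\subsection{The parameters as functions of $\eta$, and the error}
The radii $\bar r_j=\sqrt{r_jr_{j+1}}$, $1\le j<n$, divide $(0,\infty)$ into \emph{cells} $\mathcal C_1,\dots,\mathcal C_n$, with $r_j\in\mathcal C_j$. In $\mathcal C_j$ we define $p$ by means of $\nu_j$ and $\gamma_j$. Let $\mathcal V(R,\eta)$ be the integral, with respect to $r\,dr$, of the density in \eqref{virial} for $U$. This makes sense for every real $R$.

\begin{proposition}\label{error}
For $R_0$ large, $s=R/R_0\in[1,2]$ and $\eta$ near $\eta_*$, system \eqref{match} has a solution. As $R_0\to\infty$ it converges to the branch of Lemma \ref{limit}, with all derivatives in $(s,\eta)$. Moreover:
\begin{enumerate}
\item[(i)] the errors of $U$ in \eqref{radial} are supported where $2L\le|t_j|\le3L$, and are negligible together with their first derivatives;
\item[(ii)] there is $\eta(R)$, which tends to the constant $\eta_*$ with all derivatives in $s$, such that at the two ends of
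$$I_R=\big[\eta(R)-e^{-R^{1/4}},\,\eta(R)+e^{-R^{1/4}}\big]$$
the values of $\mathcal V(R,\cdot)$ have opposite signs and modulus at least $e^{-R^{1/4}}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The functions $h_j-1$, and all their derivatives in $s$ and $\rho_j$, are $O(L/R_0)$ in $L^\infty$. By Lemma \ref{curvedlemma}, system \eqref{match} converges in $C^\infty$ to \eqref{flux}, \eqref{pressure}, up to nonvanishing factors. The implicit function theorem applies by Lemma \ref{limit}(iv). Statement (i) follows from the decay in Lemma \ref{curvedlemma} and from the equations.

The density in \eqref{virial} differs from $(3H^2-|\mathbf b(r/R)|^2)\mathbf 1_{r<r_n}$ only where some $|t_j|\le3L$. By Lemma \ref{curvedlemma}, these regions contribute $O(RL)$ to $\mathcal V(R,\eta)$ and to each of its derivatives in $(s,\eta)$. Thus $R^{-2}\mathcal V(R,\eta)\to\mathcal V_0(\eta)$ in $C^\infty$. The limit has a simple zero at $\eta_*$, and (ii) follows.
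\end{proof}

From now on $\eta\in I_R$. Lemma \ref{curvedlemma} gives, in $\mathcal C_j$,
\begin{equation}\label{b1}
|f'|+|p|f\le Ce^{-|t_j|/2},\qquad\hbox{and}\quad|p|\ge c|t_j|-C\ \hbox{ on the normal sides.}
\end{equation}
Since $\iota_j>0$ for $j\ge1$, in $\mathcal C_j\cap[r_1,r_n]$ we also have
\begin{equation}\label{b2}
\begin{gathered}
c|t_j|-C\le|p_2|\le\eta R/2+C,\qquad|p_1|\le C(1+|t_j|),\\
c\le p_2'\le C\quad\hbox{if }|t_j|\ge C .
\end{gathered}
\end{equation}

\section{The linear theory}\label{s4}

Fix $\zeta\in C_c^\infty(\rho_{n-1},\rho_n)$ with $\zeta\ge0$, $\zeta\not\equiv0$, and set
$$Y=\big(0,\ \zeta(r/R)\cos\theta\,e_z\big).$$
The aim of this section is the following estimate for symmetric pairs on $\mathbb T$.

\begin{proposition}\label{linear}
There is $N_1$ such that, for every large $R_0$, some admissible $R\in[R_0,2R_0]$ has the following property. For all $\eta\in I_R$, all symmetric $w$ and all $\mathfrak c\in\R$,
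\begin{equation}\label{est}
\|w\|+|\mathfrak c|\le R^{N_1}\big(\|Q(w,\cdot)-\mathfrak c(Y,\cdot)\|_*+|(Y,w)|\big).
\end{equation}
\end{proposition}

The proof is given in Subsection \ref{s:done}, after a study of three ranges of angular frequencies. Let $\mathscr L$ be the self-adjoint operator associated with $Q$ on the symmetric pairs in $L^2(\mathbb T)$. By \eqref{Q}, $Q(w)\ge\|w\|^2-C\|w\|_2^2$ and the spectrum below $1$ is discrete. An eigenvalue is \emph{small} if its modulus is at most $2R^{-N}$, where $N$ is a large number which will be independent of $R$.

\subsection{Separation of variables}
We shall use Agmon's argument in the following form. Let $w=(\psi,a)$ be a normalized eigenfunction with a small eigenvalue. Let $\Omega$ be a region, defined by conditions on $r$, in which all $|t_j|\ge L/4$; there $\nabla_A\phi$ is negligible. Suppose that on every torus $\{r=\hbox{const}\}\subset\Omega$ the tangential part of $\int|\nabla_A\psi|^2$ is at least $\lambda\int|\psi|^2$. Then $\psi$ and $\nabla_A\psi$ are negligible in $L^2$ of the set where $\dist(\cdot,\Omega^c)\ge L/4$. To see this, test the equation with $((e^{\epsilon d}-1)^2\psi,0)$, where $d=\min\{L,\dist(\cdot,\Omega^c)\}$ and $\epsilon>0$ is small and fixed. In the same way, all of $w$ is negligible there if, on each such torus, the terms of \eqref{Q} without radial derivatives add up to at least $c\int|w|^2$.

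Near $r=\bar r_j$ we have $\dist(A_z,\eta R\mathbb Z)\ge cR$, so this argument applies to $\psi$. Let $\mathscr L^D$ be the operator obtained by imposing $\psi=0$ on the tori $r=\bar r_j$. Cutting off eigenfunctions near these tori, we obtain:
\begin{equation}\label{dir}
\hbox{if $\mathscr L$ has two eigenvalues in $[-R^{-N},R^{-N}]$, then $\mathscr L^D$ has two small ones.}
\end{equation}
Eigenvalues are counted with multiplicity.

After factoring $e^{i\Theta_j}$ out of $\psi$ in each cell, $\mathscr L^D$ has coefficients independent of $\theta$ and $z$. On pairs with zero mean in $z$ it is bounded below by $cR^2$, by \eqref{b2} and \eqref{core}. The remaining symmetric pairs split into the modes
\begin{gather*}
\psi=e^{i\Theta_j}(u\cos m\theta+iu_*\sin m\theta),\\
a=\cos m\theta\,(v_1e_\theta+v_2e_z)+\sin m\theta\,v_3e_r,\qquad m=0,1,2,\dots,
\end{gather*}
with real coefficients depending on $r$, and $u_*=v_3=0$ if $m=0$. Call $\mathscr L_m$ the corresponding operators and write $v=(v_1,v_2)$. Up to a factor comparable to $1/R$, the form $Q$ is the integral with respect to $r\,dr$ of
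\begin{equation}\label{mode}
\begin{split}
&u'^2+u_*'^2+\Big(|p|^2+\frac{m^2}{r^2}-\frac\lambda2(1-f^2)\Big)(u^2+u_*^2)-\frac{4m}rp_1uu_*+f^2(\lambda u^2+u_*^2)\\
&+\sum_{i=1}^3\Big(v_i'^2+\Big(\frac{m^2}{r^2}+f^2\Big)v_i^2\Big)+\frac{v_1^2+v_3^2-4mv_1v_3}{r^2}+4fu\,p\cdot v+4f'u_*v_3 .
\end{split}
\end{equation}

\subsection{The high frequencies}
\begin{lemma}\label{high}
There are $M,c>0$ such that $\mathscr L_m$ has no eigenvalue in $[-c,c]$ if $m\ge MR$ and $R$ is large.
\end{lemma}

\begin{proof}
Let $K$ be a large constant. For $r\ge r_1-2K$ we have $|p_1|\le C(K+|p_2|)$, by \eqref{b2}. So, if $M$ is large in terms of $K$, the quantity $(m/r-|p_1|)^2+p_2^2$ is as large as we wish for $r_1-2K\le r\le2r_n$. The same is true of $(m-1)^2/r^2$ for $r\le2r_n$. For $r\ge2r_n$ we have $f=1$ and $p=0$. Hence $Q(w)\ge\|w\|_2^2$ whenever $\psi$ vanishes for $r\le r_1-2K$.

If instead $w=(\psi,0)$ is supported in $r\le r_1-K$, then by \eqref{tail} and \eqref{core}
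$$\big\|\mathscr L_mw-\big((-\Delta_{A^0}-2H^2)\psi,0\big)\big\|_2\le Ce^{-K/2}\|w\|.$$
On functions proportional to $e^{i\gamma_1z}$, the spectrum of $-\Delta_{A^0}$ consists of the Landau levels $(2l+1)\beta_0+(d_{1,2}^-)^2$. By Lemma \ref{limit}(iii), $\|w\|_2\le C\|\mathscr L_mw\|_2+Ce^{-K/2}\|w\|$.

Let now $\mathscr L_mw=\sigma w$ with $\|w\|_2=1$ and $|\sigma|\le1$, so that $\|w\|\le C$. Write $w=w'+w''$ with $w''=(\chi\psi,0)$, where $\chi(r)$ falls from $1$ to $0$ on $[r_1-2K,r_1-K]$. We have $\|\mathscr L_mw''\|_2\le|\sigma|+C/K$, and then $\|\mathscr L_mw'\|_2\le2|\sigma|+C/K$. The two estimates above give $1\le C(|\sigma|+1/K)$. We conclude by taking $K$ large.
\end{proof}

\subsection{The low frequencies}\label{s:low}
Write $Dv=v'+v/r$. For $\w=(u,v,v_3)$ put
$$y=v'\quad\hbox{if }m=0,\qquad y=(Dv_1-mv_3/r,\ Dv_2)\quad\hbox{if }m\ge1 .$$
With $V=|p|^2+2H^2(3f^2-1)$, we define
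\begin{align*}
\n_j(\w)&=\int_{\mathcal C_j}\Big(u'^2+(1+|p|^2)u^2+f^2(|v|^2+v_3^2)+|y|^2\Big)\frac r{r_j}\,dr,\\
\q_j(\w)&=\int_{\mathcal C_j}\Big(u'^2+Vu^2+f^2(|v|^2+v_3^2)+|y|^2+4fu\,p\cdot v\Big)\frac r{r_j}\,dr .
\end{align*}
Integrating $v_2'$ or $(rv_2)'$ from a point near $r_j$, we find
\begin{equation}\label{trace}
v_2(r)^2\le C(1+|t_j|)\,\n_j(\w)\qquad\hbox{in }\mathcal C_j\cap[r_1,r_n].
\end{equation}

\begin{lemma}\label{coercive}
There are $\delta_0,c>0$ such that, for large $R$ and $0\le m\le\delta_0R$, we have $\q_j\ge c\,\n_j$ whenever $\int Z_j(t_j)u\,dr=0$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence satisfying the constraint, with $R\to\infty$, $m/R\to0$, $\n_j=1$ and $\q_j\le o(1)$. On the support of $f$ we have $|y-v'|\le o(1)(|v|+|v_3|)$. So $fv'$ is bounded in $L^2$. Along a subsequence $(u,v)$, as a function of $t_j$, converges weakly in $H^1_{loc}(\R)$ to some $(\bar u,\bar v)$ with $\n(\bar u,\bar v)\le1$ and $\int Z_j\bar u=0$.

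The difference $\q_j-\n_j$ has the form \eqref{qn}. We claim that its last two terms have uniformly small tails. On the outer side of the wall this follows from the decay of $1-f$ and $p$. On a normal side, $\int t_j^2u^2\le C$ by \eqref{b1}. Moreover, the first inequality in \eqref{tail} survives the monotone cut-off, and an integration by parts gives
$$\int_{|t_j|\ge C}|t_j|f^2|v|^2\le C\int_{|t_j|\ge C}|(f^2)'||v|^2\le C+C\int f^2|v||v'|\le C .$$
Since $|p|u$ is bounded in $L^2$, the claim follows. In the limit,
$$0\ge1-\n(\bar u,\bar v)+\q(\bar u,\bar v)\ge1-\n(\bar u,\bar v)+c\,\n(\bar u,\bar v)>0,$$
a contradiction.
\end{proof}

\begin{lemma}\label{low}
There is $\delta>0$ such that, if $N$ and then $R$ are large, $\mathscr L_m$ has no small eigenvalue for $m=0$ and for $2\le m\le\delta R$, and $\mathscr L_1$ has at most one.
\end{lemma}

\begin{proof}
Suppose not. If $m\ne1$, let $w$ be a normalized eigenfunction with a small eigenvalue. If $m=1$, let $w$ be a normalized combination of two of them, chosen so that $\int Z_1(t_1)u\,dr=0$.

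On the normal sides $(m/r-|p_1|)^2+p_2^2\ge ct_j^2$ for $|t_j|\ge C$, by \eqref{b2} and \eqref{core}. By Agmon's argument, after a negligible change we may assume that $\psi=0$ on the normal sides for $|t_j|\ge L$, and that $w=0$ for $r\ge2r_n$. Then $\|w\|\le C$ and $Q(w)\le3R^{-N}$. We call a number, or a function in $L^2(r\,dr)$, \emph{controlled} if it is $O(R^{C-N/2})$ with $C$ independent of $N$. We shall prove that $w$ is controlled, which is absurd for large $N$.

\smallskip
\emph{Step 1: $m=0$.} Here $\Gamma(w)=0$, and by \eqref{mode} we have $\sum_jr_j\q_j(\w)\le CR^{1-N}$. In $\mathcal C_j$ put $h=r/r_j$, $t=t_j$ and
$$\W=(f',\ p'+\mathbf g/r_j,\ 0),\qquad\mathbf g=(p_1/h,\ tp_2').$$
This is a radial displacement of the layer. By \eqref{radial}, up to negligible errors, $y(\W)=(f^2p_1,hf^2p_2)$ and
\begin{equation}\label{df}
-f'''-\frac{f''}r+\frac{f'}{r^2}+Vf'+2f\,p\cdot p'=0 .
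\end{equation}
Integrating by parts, we obtain
$$r_j\,\q_j(\W,\w)=\int\Big(2fu\,p\cdot\mathbf g+f^2(\mathbf g-p)\cdot v+tf^2p_2v_2'\Big)dt+O(R^{-1})\,\n_j(\w)^{1/2}.$$
The right-hand side is $O(\n_j(\w)^{1/2})$. Let $(F,P)$, with $P=(P_1,P_2)$, now denote the $j$-th planar layer. For $\w=\W$ the integral converges, as $R\to\infty$, to
$$\int(F^2)'(P_1^2+tP_2P_2')+F^2(tP_2'-P_2)P_2'+tF^4P_2^2=-2\int F^2P\cdot P'=-\Big[|P'|^2\Big]_{-\infty}^{+\infty}.$$
This is $0$ for a film and $H^2$ for the wall.

In $\mathcal C_j$ write $\w=\xi_j\W+\w^\perp$, where $\w^\perp$ satisfies the constraint of Lemma \ref{coercive}, and put $\n_j^\perp=\n_j(\w^\perp)$. We get
\begin{equation}\label{m0}
\sum_jr_j\q_j(\w)\ge cR\sum_j\n_j^\perp+H^2\xi_n^2-o(1)\sum_j\xi_j^2 .
\end{equation}
The function $v_2$ is continuous at $\bar r_j$. On both sides of this point the $v_2$-component of $\W$ lies between $c$ and $C$, by \eqref{b2}. So \eqref{trace} gives
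\begin{equation}\label{chain}
\max\{\xi_j^2,\xi_{j+1}^2\}\le C\min\{\xi_j^2,\xi_{j+1}^2\}+CR(\n_j^\perp+\n_{j+1}^\perp).
\end{equation}
Hence the last term in \eqref{m0} is absorbed by the others, and all $\xi_j$ and $(\n_j^\perp)^{1/2}$ are controlled. Then $u$, $v'$ and $fv$ are controlled, and so is $v$ by Poincar\'e's inequality.

\smallskip
\emph{Step 2: $m\ge1$, gauge invariant quantities.} Gauge invariance gives
$$\E''(U)[(i\chi\phi,\nabla\chi),(\psi,a)]=-\E'(U)[(i\chi\psi,0)].$$
We take $\chi=(u_*/f)\sin m\theta$. On the support of $\chi$ the pair $U$ is an exact solution, except for a negligible error outside the wall, where $f$ is close to $1$. So we change $\E''(U)[w,w]$ negligibly if we replace $u_*$ by $0$, and $v_1,v_3$ by
$$\tilde v_1=v_1-\frac{mu_*}{rf},\qquad\tilde v_3=v_3-\Big(\frac{u_*}f\Big)'.$$
This does not change $y$. In this step $\w=(u,v,v_3)$ denotes the new variables. A direct computation, together with $\int(v_2'^2+v_2^2/r^2)r\,dr=\int(Dv_2)^2r\,dr$, shows that the second variation is a multiple, comparable to $1/R$, of
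\begin{equation}\label{unitary}
\sum_jr_j\,\hat\q_j(\w)+(m^2-1)\int_0^\infty\frac{u^2+v_2^2}r\,dr,\qquad\hat\q_j:=\q_j+\int_{\mathcal C_j}\frac{u^2}{r\,r_j}\,dr .
\end{equation}

Now take $\W=(f',\,p',\,p_1/(mr))$. By \eqref{radial}, $y(\W)=f^2p$ up to a negligible error. In $\hat\q_j(\W,\w)$ the terms containing $u$ cancel by \eqref{df}, and those containing $v$ form the derivative of $rf^2p\cdot v/r_j$. What remains is
$$\hat\q_j(\W,\w)=\Big(\frac1m-m\Big)\frac1{r_j}\int_{\mathcal C_j}f^2p_1v_3\,dr+O(e^{-c\sqrt R})\,\n_j(\w)^{1/2}.$$
Decompose $\w=\xi_j\W+\w^\perp$ as before, and note that $|\xi_j|\le C$. By Lemma \ref{coercive},
\begin{equation}\label{m1}
\hat\q_j(\w)\ge c\,\n_j^\perp-C\frac{(m-1)^2}{R^2}\xi_j^2-Ce^{-c\sqrt R}.
\end{equation}

If $m=1$, this controls $(\n_j^\perp)^{1/2}$. Inequality \eqref{chain} still holds and $\xi_1=0$, so all $\xi_j$ are controlled.

If $2\le m\le\delta R$, let $T=c_0R/m$, with $c_0$ small and fixed. There is an interval in $\mathcal C_j\cap[r_1,r_n]$ on which $|t_j|$ runs from $T$ to $2T$. If $\delta$ is small, $p_2'\ge c$ there. By \eqref{trace}, $\xi_j^2\le Cv_2^2+CT\n_j^\perp$ on this interval, and averaging gives
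$$\frac mR\,\xi_j^2\le C\,m^2\int_{\mathcal C_j}\frac{v_2^2}{r\,r_j}\,dr+C\n_j^\perp .$$
As $m/R\le\delta$, for small $\delta$ the term with $\xi_j^2$ in \eqref{m1} is absorbed in \eqref{unitary}. Again all $\xi_j$ and $(\n_j^\perp)^{1/2}$ are controlled.

In both cases $\E''(U)[w,w]\ge-Ce^{-c\sqrt R}$, so $\Gamma(w)$ is controlled as well.

\smallskip
\emph{Step 3: $m\ge1$, conclusion.} We return to the original variables. By Step 2, the following functions are controlled: $u$, $Dv_2$ and hence $v_2$,
$$y_1=Dv_1-\frac mrv_3,\qquad g:=f\tilde v_1=fv_1-\frac mru_*,\qquad\Gamma_m:=Dv_3-\frac mrv_1-fu_* .$$
Here $\Gamma(w)=\Gamma_m\sin m\theta$. Multiplying $\Gamma_m$ by $rv_1/m$ and integrating by parts, we find
$$\int(v_1^2+v_3^2+u_*^2)\,r\,dr=-\int\frac rm\big(\Gamma_mv_1+y_1v_3+gu_*\big)\,r\,dr .$$
Since $r\le2r_n$ on the support of $w$, also $v_1$, $v_3$ and $u_*$ are controlled.
\end{proof}

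\subsection{The intermediate frequencies: avoiding resonances}
\begin{lemma}\label{middle}
If $N$ and then $R_0$ are large, there is an admissible $R\in[R_0,2R_0]$ such that $\mathscr L_m$ has no small eigenvalue for $\delta R\le m\le MR$ and $\eta\in I_R$.
\end{lemma}

\begin{proof}
For $\tau>0$, let $Q_j(\tau,s)$ be the form on the line obtained from \eqref{mode} as follows. We use the $j$-th curved layer for $R=sR_0$ and $\eta=\eta(R)$. We replace $r$ by $r_jh_j(t)$ and $m$ by $\tau r_j$, and we integrate against $h_j\,dt$. This form is bounded on the fixed space
$$\mathcal D_j=\big\{(u,u_*,v,v_3)\in H^1(\R):\ |P_j|u,\ |P_j|u_*\in L^2\big\}.$$
By Lemma \ref{curvedlemma} and Proposition \ref{error}, as $R_0\to\infty$ it converges in norm to a form $Q_j^\infty(\tau)$, locally uniformly with all derivatives in $(\tau,s)$. The limit is a polynomial in $\tau$ and does not depend on $s$.

Suppose that $\mathscr L_m$ has a small eigenvalue for some $\eta\in I_R$. Since $m\ge\delta R$, Agmon's argument applies to the whole eigenfunction, which is therefore negligible where all $|t_j|\ge L$. We cut it off near a layer which carries a fixed fraction of its norm. Changing $\eta$ to $\eta(R)$ changes the form by $O(e^{-R^{1/4}})$. So for some $j$
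\begin{equation}\label{res}
\|Q_j(\tau_m(s),s)^{-1}\|\ge cR_0^N,\qquad\tau_m(s):=\frac m{sR_0\,\rho_j(s)},
\end{equation}
where the norm is infinite if there is no inverse. Here $\tau_m(s)$ lies in a fixed compact subset of $(0,\infty)$.

For $\tau>0$ the form $Q_j^\infty(\tau)$ is coercive up to a compact term. Indeed, on the normal sides the potential of $(u,u_*)$ tends to infinity and that of $(v,v_3)$ is at least $\tau^2$. For large $\tau$ its kernel is trivial, by the proof of Lemma \ref{high} with $\tau$ in place of $m/r$. By the analytic Fredholm theorem, it is invertible on our compact set except at finitely many points. So for large $R_0$, \eqref{res} can only hold in arbitrarily small fixed intervals around these points.

Let $\tau_0$ be one of them. For $\tau$ near $\tau_0$, the form $Q_j(\tau,s)$ is uniformly invertible on the orthogonal complement of $\ker Q_j^\infty(\tau_0)$. Let $\mathfrak d(\tau,s)$ be the determinant of its Schur complement on this kernel. Then $\|Q_j^{-1}\|\le C/|\mathfrak d|$. Moreover $\mathfrak d$ converges in $C^\infty$ to an analytic function of $\tau$ alone, which has a zero of some finite order $l$ at $\tau_0$.

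Fix a sufficiently small interval around $\tau_0$. The values of $s$ for which $\tau_m(s)$ lies in it form an interval, on which $\tau_m'\le-c$ and all derivatives of $\tau_m$ are bounded. There the function $g_m(s)=\mathfrak d(\tau_m(s),s)$ satisfies $|g_m^{(l)}|\ge c$, while \eqref{res} implies $|g_m(s)|\le CR_0^{-N}$.

Distinct admissible values of $s$ differ by at least $cR_0^{-2}$. If \eqref{res} held at $l+1$ of them in this interval, the $l$-th divided difference of $g_m$ would be $O(R_0^{2l-N})$. This is impossible if $N>2l$. There are $O(R_0)$ relevant values of $m$ and finitely many pairs $(j,\tau_0)$. So only $O(R_0)$ admissible values of $R$ are excluded, out of at least $cR_0^2$.
\end{proof}

\subsection{Proof of Proposition \ref{linear}: completed}\label{s:done}
Fix $N$ large and take $R$ from Lemma \ref{middle}. By \eqref{dir} and Lemmas \ref{high}, \ref{low} and \ref{middle}, $\mathscr L$ has at most one eigenvalue in $[-R^{-N},R^{-N}]$. Consider the covariant translation
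$$W=\big(\partial_1\phi-iA_1\phi,\ \partial_1A-\nabla A_1\big),$$
which is symmetric and compactly supported. Now $\E''(U)W$ is the covariant $x_1$-derivative of the error, and $\Gamma(W)$ is the first component of the error in the second equation of \eqref{GL}. So $\mathscr LW$ is negligible. Moreover $\|W\|_2,\|Y\|_2\le R^C$, and by \eqref{b2}
\begin{equation}\label{YW}
(Y,W)=\int_{\mathbb T}\zeta(r/R)A_z'(r)\cos^2\theta\ge cR .
\end{equation}
Hence $\mathscr L$ has exactly one eigenvalue in that interval. It is negligible, and its normalized eigenfunction $w_0$ differs negligibly from $W/\|W\|_2$. In particular $(Y,w_0)\ge R^{-C}$.

Let $g=Q(w,\cdot)-\mathfrak c(Y,\cdot)$. Testing with $w_0$ gives $|\mathfrak c|\le R^C\|g\|_*+Ce^{-c\sqrt R}\|w\|$. By the spectral theorem, the component of $w$ orthogonal to $w_0$ has norm at most $R^{N+C}(\|g\|_*+|\mathfrak c|)$. The remaining component is then estimated through $(Y,w)$. This proves \eqref{est}.\qed

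\section{Proof of Theorem \ref{main}}\label{s5}

We fix a large $R$ as in Proposition \ref{linear} and let $k\to\infty$. In this section $o(1)$ refers to this limit, and is uniform for $\eta\in I_R$.

\subsection{Bending the ansatz}
Put $\mathcal R=k/(\eta R)$ and describe $X\in\R^3$ by
$$X=\big((\mathcal R+x_1)\cos(z/\mathcal R),\ (\mathcal R+x_1)\sin(z/\mathcal R),\ x_2\big),\qquad x_1\ge-\mathcal R .$$
The Euclidean metric is $dx_1^2+dx_2^2+(1+x_1/\mathcal R)^2dz^2$, and $r$ is the distance from a circle of radius $\mathcal R$. One period in $z$ is the rotation of angle $2\pi/k$, and $S$ is the half turn about the first axis.

For $r\le\mathcal R/2$ we keep the function $\phi$ and the $1$-form $A$ of Subsection \ref{s:glue}. For $r\ge2r_n$ they equal $(e^{i\nu_n\theta},\nu_nd\theta)$. We extend them to $\R^3$ as a pure gauge. To do so we deform $\theta$, for $\mathcal R/2\le r\le3\mathcal R/4$, into the argument of
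$$x_1+ix_2+\frac{r^2}{2\mathcal R}=\frac{|X|^2-\mathcal R^2}{2\mathcal R}+iX_3,$$
a smooth function which vanishes only on the circle. Call $U_k$ the resulting smooth pair, and $Q_k$ its form \eqref{Q}. We define $Y$ by the same formula as before, with $e_z$ the unit vector in the direction of $z$. Its vector part is divergence free.

We work with symmetric pairs which are invariant under the rotation of angle $2\pi/k$. In norms, scalar products and variations of $\E$, integrals over $\R^3$ are divided by $k$. On any region where $r$ is bounded, the metric converges smoothly to that of $\mathbb T$. So by Proposition \ref{error} the error $\E'(U_k)$ is supported in $r\le2r_n$, and is negligible when $k$ is large.

\subsection{The nonlinear problem}
\begin{proposition}\label{nonlinear}
For $k$ large and every $\eta\in I_R$ there are a smooth $w$ and $\mathfrak c\in\R$, depending continuously on $\eta$, such that
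\begin{equation}\label{proj}
\E'(U_k+w)=\mathfrak c\,(Y,\cdot).
\end{equation}
The densities of $\E$ and $\mathcal V$ for $U_k+w$ differ from those for $U_k$ by a negligible amount in the normalized $L^1$ norm.
\end{proposition}

\begin{proof}
\emph{The linear estimate.} Let $\Lambda=R^{N_1+2}$, and let $\chi(r)$ fall from $1$ to $0$ on $[\Lambda,2\Lambda]$. By \eqref{Q},
$$Q_k(\chi w,w')=Q_k(w,\chi w')+O(\Lambda^{-1})\|w\|\|w'\|.$$
We apply \eqref{est} to $\chi w$; replacing $Q$ by $Q_k$ costs $o(1)(\|w\|+|\mathfrak c|)$. For $(1-\chi)w$ we use that $Q_k\ge\|\cdot\|^2$ where $U_k$ is a pure gauge. Absorbing the errors, we obtain \eqref{est} for $Q_k$, with constant $CR^{N_1}$. The bordered operator in \eqref{est} is symmetric, hence it is invertible.

\emph{The contraction.} Far from the circle the normalized Sobolev constant depends on $k$, so we use the weight $\omega=\max\{1,\min\{r,\mathcal R\}/\Lambda\}$. For invariant scalar functions $g$ and large $k$,
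\begin{equation}\label{sob}
\|\omega^{-1/2}g\|_{4}\le CR\,\|g\|_{H^1}.
\end{equation}
In $r\le\mathcal R/2$ this is the Sobolev inequality of $\mathbb T$. In $r\ge\mathcal R/2$ the inequality of $\R^3$ gives the constant $Ck^{1/4}(\Lambda/\mathcal R)^{1/2}=o(1)$.

We solve $J'(w)=\mathfrak c(Y,\cdot)$, $(Y,w)=0$ by writing $w=\hat w/\omega$ and testing with $\omega w'$. We have $\omega=1$ on the supports of $Y$ and of the error. Since $|\nabla\omega|\le\omega/\Lambda$,
$$Q_k(\hat w/\omega,\omega w')=Q_k(\hat w,w')+O(\Lambda^{-1})\|\hat w\|\|w'\|,$$
so the linear part still has an inverse of norm at most $CR^{N_1}$. By \eqref{NL}, \eqref{sob} and the diamagnetic inequality, the map $\hat w\mapsto\mathscr N'(\hat w/\omega)[\omega\,\cdot]$ is a sum of a quadratic and a cubic map, with norms at most $R^C$. The contraction principle gives a solution with $\|\hat w\|$ negligible, unique in a ball of radius $R^{-C}$. The statement on the densities follows from \eqref{sob}. For fixed $k$ the data depend continuously on $\eta$, and so does the solution. By symmetry, the equation holds for all test pairs in $H^1$.

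\emph{The gauge.} Test the equation with $(i\chi(\phi+\psi),\nabla\chi)$, where now $\chi\in C_c^\infty(\R^3)$ is arbitrary. Both $\E'$ and $(Y,\cdot)$ vanish on this pair. So $\Gamma=\Gamma(w)\in L^2$ solves
$$-\Delta\Gamma+\big(f^2+\langle\phi,\psi\rangle\big)\Gamma=0 .$$
As $\psi\Gamma\in L^{6/5}$, we have $\Gamma\in H^1$. Poincar\'e's inequality on the discs $r\le3r_n$ and \eqref{sob} give
$$cR^{-2}\|\Gamma\|_{H^1}^2\le\int|\nabla\Gamma|^2+f^2\Gamma^2\le CR^2\|\hat w\|\,\|\Gamma\|_{H^1}^2 .$$
Hence $\Gamma=0$ and \eqref{proj} holds. Together with $\Gamma=0$ this is a subcritical elliptic system with smooth data, so $w$ is smooth.
\end{proof}

\subsection{The reduced problem}
We set $\mathcal V_k(\eta)=k^{-1}\mathcal V(U_k+w)$, with $\mathcal V$ as in \eqref{virial} and $w$ from Proposition \ref{nonlinear}.

\begin{lemma}\label{reduced}
For $k$ large, if $\mathcal V_k(\eta)=0$ then $\mathfrak c=0$.
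\end{lemma}

\begin{proof}
Write $U_k+w=(\tilde\phi,\tilde A)$. We test \eqref{proj} with $(\xi\cdot\nabla_{\tilde A}\tilde\phi,\ d\tilde A(\xi,\cdot))$, where $\xi=\chi(X/T)X$ and $\chi\in C_c^\infty$ equals $1$ near the origin. Up to a gauge transformation, this is the inner variation along $\xi$. So the left-hand side is the integral of the stress tensor against $\nabla\xi$. The energy is finite, so we may let $T\to\infty$, and we obtain
$$-\frac12\mathcal V_k(\eta)=\mathfrak c\,\big(Y,(0,d\tilde A(X,\cdot))\big).$$
On the support of $Y$ we have $X/\mathcal R=\partial_{x_1}+o(1)$. Hence the scalar product on the right equals
$$\mathcal R\big((Y,W)+O(e^{-c\sqrt R})+o(1)\big),$$
which is not zero by \eqref{YW}.
\end{proof}

\subsection{Proof of Theorem \ref{main}: completed}
By Proposition \ref{nonlinear}, the function $\mathcal V_k$ is continuous on $I_R$ and
$$\mathcal V_k(\eta)=\frac{4\pi^2}{\eta R}\,\mathcal V(R,\eta)+O(e^{-c\sqrt R})+o(1).$$
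At the ends of $I_R$ the first term has opposite signs and modulus at least $cR^{-1}e^{-R^{1/4}}$, by Proposition \ref{error}(ii). So, if $R$ was fixed large enough, $\mathcal V_k$ has a zero in $I_R$ for every large $k$. For this value of $\eta$, Lemma \ref{reduced} shows that $(\phi_k,A_k)=U_k+w$ is a smooth solution of \eqref{GL}.

Its energy divided by $k$ differs by $O(e^{-c\sqrt R})+o(1)$ from the energy of $U$ on $\mathbb T$. The latter is bounded for $\eta\in I_R$, and it is at least $cR$ because $\phi=0$ for $r\le r_1/2$. The energy in $r\ge2r_n$, divided by $k$, is negligible. Since $R$ is fixed and $\mathcal R=k/(\eta R)$, all the assertions of the theorem follow.\qed

\end{document}
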